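\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{{\rm d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf STEP #1: #2.}}

\begin{document}
\title[The Pekar process at the collapse transition]{The collapse transition of mean-field self-attracting Brownian motion and the Pekar process at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian motion in $\R^d$, $d\ge2$, up to time $t$ under a self-attractive mean-field interaction of strength $\beta$ with a short-range, positive definite potential. We determine the size of the path for every $\beta$. Below a threshold $\beta_c$ the path is diffusive, and above it the size stays bounded. For $d\ge3$ it stays bounded at $\beta_c$ as well. In the plane the critical path has size $t^{1/4}$. Its scaling limit is a randomly dilated Pekar process, built from the ground state $Q$ of the cubic Schr\"odinger equation. The law of the dilation is explicit and contains the exponent $\theta=\frac32-\|Q\|_2^2/4\pi\approx0.569$.

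The same exponent governs the renormalized self-intersection local time $\gamma$ of planar Brownian motion. We show that $\E\e^{\beta\gamma}$ diverges like $(\beta_c-\beta)^{-\theta}$, so the exponential moment at the critical constant of Bass and Chen is infinite. The proofs rest on the exact asymptotics of a Lifshitz tail. These also give Gumbel fluctuations for the principal eigenvalue of the planar Anderson Hamiltonian with white noise potential.
\end{abstract}
\maketitle

\section{Motivation and introduction}

\subsection{Motivation}
A Brownian path that attracts itself through a mean-field interaction can either spread out diffusively or pay entropy to stay inside a droplet. For the three-dimensional Coulomb potential, which comes from the strongly coupled polaron, the droplet always wins. Donsker and Varadhan \cite{DV} computed the free energy. Bolthausen, K\"onig and Mukherjee \cite{BKM}, building on \cite{MV,KM}, identified the limiting path as the \emph{Pekar process} predicted by Spohn \cite{Sp}. This picture has since been confirmed for the polaron itself, see \cite{MV2,Br}.

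The Coulomb coupling constant can be scaled away. For a short-range potential in $d\ge2$ it cannot, and there is a \emph{collapse transition}. On the lattice, Brydges and Slade \cite{BrS} proved diffusive behavior for weak attraction. Bolthausen and Schmock \cite{BS} proved that the walk is collapsed when the attraction is strong enough to make the free energy positive; see \cite{Bo02} for a survey. Two questions remain. Does the diffusive phase extend up to the point where the free energy becomes positive? What does the path do at that point? Large deviation theory cannot answer the second question, because the competing strategies have the same exponential weight there. In the plane this is true of droplets of all large sizes at once.

The planar case is tied to Varadhan's renormalized self-intersection local time $\gamma$ \cite{Va}. Le Gall \cite{LG} showed that $\E\e^{\beta\gamma}$ is finite for small $\beta>0$ and infinite for large $\beta$. Bass and Chen \cite{BC} expressed the threshold through the sharp Gagliardo--Nirenberg constant. To our knowledge, it has remained open whether the moment is finite at the threshold, that is, whether the critical self-attracting polymer measure exists. The present paper answers these three questions for Brownian motion.

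\subsection{The model and the problem}
Let $W$ be a standard Brownian motion in $\R^d$, $d\ge2$, started at the origin, with law $\P$ and occupation measure $L_t=\frac1t\int_0^t\delta_{W_s}\d s$. Fix a smooth radial probability density $\varphi$ supported in $\{|x|\le\frac12\}$, and put $V=\varphi*\varphi$. For $\beta>0$ define
\begin{equation}
\d\widehat\P_{\beta,t}=\frac1{Z_{\beta,t}}\,\e^{\beta tH(L_t)}\,\d\P,\qquad
H(\mu)=\frac12\iint V(x-y)\,\mu(\d x)\mu(\d y)=\frac12\|\varphi*\mu\|_2^2 .
\end{equation}
The free energy $\lim_t\frac1t\log Z_{\beta,t}$ is given by the Pekar formula \cite{DV,MV}
\begin{equation}\label{rho}
\rho(\beta)=\sup_{\|f\|_2=1}\cE(f),\qquad \cE(f)=\beta H(f^2)-\tfrac12\|\nabla f\|_2^2 .
\end{equation}
It vanishes for $\beta\le\beta_c$ and is positive for $\beta>\beta_c$, where
\begin{equation}\label{betac}
\beta_c=\inf_{\|f\|_2=1}\frac{\|\nabla f\|_2^2}{2H(f^2)}\in(0,\infty).
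\end{equation}
Our aim is to describe $W$ under $\widehat\P_{\beta,t}$ for every $\beta$, and above all for $\beta=\beta_c$.

Let $\psi>0$ be integrable, with $\nabla\psi/\psi$ bounded. We write $X^\psi$ for the diffusion with generator $\frac12\Delta+\frac{\nabla\psi}{\psi}\cdot\nabla$ and initial density $\psi/\int\psi$. We call $X^\psi-X_0^\psi$ the \emph{Pekar process} of $\psi$. For the Coulomb maximizer it is the limit found in \cite{BKM}.

In the plane, let $Q\in H^1(\R^2)$ be the positive radial solution of $\Delta Q-Q+Q^3=0$, and put
\begin{equation}
M=\|Q\|_2^2\approx11.70,\qquad \theta=\frac32-\frac M{4\pi},\qquad b=\frac18\|\nabla (Q^2)\|_2^2\int|x|^2V(x)\,\d x .
\end{equation}
Inequality \eqref{GN} below and dilations of $Q$ show that $\beta_c=M/2$ for every $V$. Testing \eqref{GN} with a Gaussian gives $M\le4\pi$. Hence $\frac12\le\theta<\frac32$, and no other information on the value of $\theta$ will be used. With $V_\eps=\eps^{-d}V(\cdot/\eps)$ and $d=2$, we set
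\begin{equation}
\alpha_\eps(\tau)=\frac12\int_0^\tau\!\!\int_0^\tau V_\eps(W_s-W_u)\,\d s\,\d u,\qquad
\gamma_\eps=\alpha_\eps(1)-\E\alpha_\eps(1),\qquad \gamma=\gamma_0=\lim_{\eps\to0}\gamma_\eps .
\end{equation}

\section{Main results}

\subsection{The phase diagram}

\begin{theorem}\label{thm-phase}
\begin{enumerate}
\item[(a)] Let $\beta<\beta_c$. The law of $(t^{-1/2}W_{st})_{s\le1}$ under $\widehat\P_{\beta,t}$ converges in total variation. The limit is $\P$ if $d\ge3$, and $\e^{\beta\gamma}\d\P/\E\e^{\beta\gamma}$ if $d=2$.
\item[(b)] Let $\beta>\beta_c$, or let $\beta=\beta_c$ and $d\ge3$. Then
$$\lim_{K\to\infty}\limsup_{t\to\infty}\,\sup_{s\le t}\widehat\P_{\beta,t}(|W_s|>K)=0 .$$
Moreover, \eqref{rho} has a positive maximizer. If it is unique up to shifts, then $W$ converges to its Pekar process, in total variation on bounded time intervals.
\item[(c)] Let $\beta=\beta_c$ and $d=2$. Then $t^{-1/4}W_t$ converges in law to a random variable with a density.
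\end{enumerate}
\end{theorem}

For $\beta>\beta_c$, part (b) is the continuum counterpart of \cite{BS}. For small $\beta$, part (a) is the counterpart of \cite{BrS}. The new statements are that the two phases meet, and what happens where they meet.

\subsection{The critical point in the plane}
Our main result refines Theorem \ref{thm-phase}(c) and covers the critical window.

\begin{theorem}\label{thm-crit}
Let $d=2$, $z\in\R$ and $\beta=\beta_c(1+z/\sqrt t)$. Put
$$\pi_z(y)=y^{\theta-1}\exp\Big\{\frac{zy}2-\frac{by^2}{2M}\Big\},\qquad y>0.$$
There is $C_V\in(0,\infty)$ such that, as $t\to\infty$,
\begin{equation}\label{Zcrit}
Z_{\beta,t}\sim C_V\,t^{\frac34+\frac M{8\pi}}\int_0^\infty\pi_z(y)\,\d y .
\end{equation}
Let $X=X^Q$, let $X'$ have density $Q/\int Q$, and let $Y$ have density $\pi_z/\int\pi_z$, all three independent. Then, under $\widehat\P_{\beta,t}$,
$$\big(t^{-1/4}W_{s\sqrt t}\big)_{s\ge0}\longrightarrow\big(Y^{-1/2}(X_{Ys}-X_0)\big)_{s\ge0}$$
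in total variation on bounded time intervals. Jointly with this, in law, $t^{-1/4}W_t$ converges to $Y^{-1/2}(X'-X_0)$, and the image of $L_t$ under $x\mapsto t^{-1/4}x$ converges to $M^{-1}Y\,Q^2(X_0+\sqrt Yx)\,\d x$.
\end{theorem}

Thus the critical droplet has a deterministic shape but a random size. At $z=0$, the variable $bY^2/2M$ has the Gamma distribution with shape parameter $\theta/2$, whatever $V$ is.

\begin{theorem}\label{thm-gamma}
There is $C\in(0,\infty)$ such that
$$\E\e^{\beta\gamma}\sim C(\beta_c-\beta)^{-\theta}\qquad\text{as }\beta\uparrow\beta_c=M/2 .$$
In particular, $\E\e^{\beta_c\gamma}=\infty$.
\end{theorem}

The analogous threshold question for the focusing Schr\"odinger measure on the circle has the opposite answer: Oh, Sosoe and Tolomeo \cite{OST} showed that the critical partition function is finite there.

\subsection{A sharp Lifshitz tail}
Let $\xi$ be white noise on the torus $\T_\ell=(\R/\ell\mathbb Z)^d$, with law $\bP$. Let $\Phi=\Phi_\eps$ be convolution with $\eps^{-d}\varphi(\cdot/\eps)$. For a potential $p$ on $\T_\ell$, let $\lambda_1(p)>\lambda_2(p)\ge\dots$ be the eigenvalues of $\Delta+p$. We measure potentials in the form norm
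$$\|p\|_*=\sup\big\{|\la p,fg\ra|\colon\|f\|_{H^1},\|g\|_{H^1}\le1\big\},\qquad\|f\|_{H^1}^2=\|f\|_2^2+\|\nabla f\|_2^2 .$$
Clearly $\|p\|_*\le\|p\|_\infty$. For $d=2$, also $\|p\|_*\le C\|p\|_2$, uniformly in $\ell\ge1$.

\begin{theorem}\label{thm-tail}
Let $d=2$, fix $A\ge5$, and let $p=h\Phi_\eps\xi$. The following hold as $h\to0$, uniformly in $h^A\le\eps\le A$ and $h^{-5}\le\ell\le h^{-A}$.
\begin{enumerate}
\item[(a)] If $\eps\le h^{2/3}$, then, with a constant $c_*>0$ that depends only on $\varphi$,
$$\bP(\lambda_1(p)>1)\sim c_*\,\ell^2\,h^{-1}\eps^{-M/2\pi}\exp\Big\{-\frac{M+(b+o(1))\eps^2}{h^2}\Big\}.$$
\item[(b)] If $\eps\ge h^{2/3}$, then $\bP(\lambda_1(p)>1)\le\e^{-(M+c\eps^2)/h^2}$ for some $c>0$.
\item[(c)] For every $\delta>0$ there is $c>0$ such that
$$\bP\big(\lambda_1(p)>1,\ \inf_x\|p(\cdot+x)-Q^2\|_*>\delta\big)\le\e^{-(M+c)/h^2}.$$
\end{enumerate}
\end{theorem}

Prefactors of this kind were computed by non-rigorous instanton methods in \cite{ZL,BP}, and the form of (a) should be credited to that work. The rigorous planar results that we know are on the exponential scale \cite{CvZ,HsL,Ma}. The link between the Lifshitz tail and $\gamma$ is used in \cite{Ma}. See also \cite{Pa} for the shape of Brownian occupation measures with large intersections.

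The regularization can be removed. By \cite{AC,La}, the limit
$$\Lambda_\ell=\lim_{\eps\to0}\Big(\lambda_1(\Phi_\eps\xi)-\frac1{2\pi}\log\frac1\eps\Big)$$
exists in probability for $d=2$. It is the principal eigenvalue of the Anderson Hamiltonian $\Delta+\xi$ on $\T_\ell$.

\begin{theorem}\label{thm-gumbel}
There is $c\in\R$ such that, for all $y\in\R$,
$$\lim_{\ell\to\infty}\bP\big(M\Lambda_\ell-2\log\ell-\theta\log\log\ell-c\le y\big)=\exp\{-\e^{-y}\}.$$
\end{theorem}

The leading order is due to Chouk and van Zuijlen \cite{CvZ}, for Dirichlet boundary conditions. Gumbel fluctuations are part of a conjecture of Hsu and Labb\'e \cite{HsL}. We do not treat the further eigenvalues, which that conjecture also covers.

\subsection{Earlier results used in the proofs}
Apart from textbook material, we use three facts.

\smallskip\noindent
{\bf (Q1)} \cite{We83,Kw,Li} The function $Q$ is unique, smooth and exponentially decaying, with $\|\nabla Q\|_2^2=M$ and $\|Q\|_4^4=2M$. For $f\in H^1(\R^2)$,
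\begin{equation}\label{GN}
\|f\|_4^4\le\frac2M\|f\|_2^2\|\nabla f\|_2^2\le\frac1{2M}\|f\|_{H^1}^4 .
\end{equation}
If $f_j\ge0$, $\|f_j\|_{H^1}^2\to2M$ and $\|f_j\|_4^4\to2M$, then $f_j\to Q$ in $H^1$ after suitable shifts.

\smallskip\noindent
{\bf (Q2)} \cite{We85,Kw} The operator $1-\Delta-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q$ and $\partial_2Q$.

\smallskip\noindent
{\bf (G)} \cite{Bor} If $\bP(\xi\in\mathcal A)\ge\frac12$, then $\xi\in\mathcal A+\{g\colon\|g\|_2\le r\}$ with probability at least $1-\e^{-r^2/2}$.

\subsection{Heuristic proof of Theorem \ref{thm-crit}}
Rescale time to $[0,1]$, so that the range of the interaction is $\eps=t^{-1/2}$. The path measure is the annealed law of Brownian motion in the potential $\sqrt\beta\,\Phi_\eps\xi$. A droplet of size $\lambda^{-1/2}$ corresponds to an eigenvalue $\lambda$ of $\Delta+2\sqrt\beta\,\Phi_\eps\xi$. It gains $\e^{\lambda/2}$ and costs $\e^{-\beta_c\lambda/2\beta}$. These factors cancel at $\beta_c$, so the corrections decide.

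Each of the two translations and the dilation contributes $\lambda^{1/2}$. The fluctuations on scales between $\eps$ and $\lambda^{-1/2}$ contribute $(\eps^2\lambda)^{-M/4\pi}$. The positive range of $V$ costs $\e^{-c\eps^2\lambda^2}$. The resulting weight is proportional to $\lambda^{\theta}\e^{-c\lambda^2/t}\,\d\lambda/\lambda$. Since $\theta>0$, it lives on $\lambda\asymp\sqrt t$, which means size $t^{1/4}$ in the original units.

As in \cite{BKM}, we first prove a tube property, here Theorem \ref{thm-tail}(c), and we identify the path by a ground state transform. In place of their path exchange we use a Laplace expansion around a manifold of maximizers, in the spirit of \cite{Bo87}. It needs no renormalization theory, because a cutoff that is polynomial in $h$ affects the form norm only logarithmically. Droplets outside this polynomial range are handled by an induction on scales.

\section{Localization in a Gaussian potential}\label{sec-loc}

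We identify $\T_\ell$ with the cube $[-\ell/2,\ell/2)^d$. Functions on $\R^d$ are restricted to the cube. Functions on $\T_\ell$ and their gradients are extended by zero, and convergence as $\ell\to\infty$ is understood in this sense. By averaging over the position of the cube, every $f\in H^1(\T_\ell)$ has a shift within $H^1$-distance $C\ell^{-1/2}\|f\|_{H^1}$ of a function that vanishes within distance $1$ of the boundary. We call this replacement \emph{cutting}. The constants $c,C>0$ may change from line to line.

Let $\psi_k$ be orthonormal eigenfunctions of $\Delta+p$, with $\psi_1>0$. Put $w_k=\ell^{-d}(\int\psi_k)^2$, so that $\sum_kw_k=1$. Let $X_s=X_0+W_s$ with $X_0$ uniform on $\T_\ell$. For $p=h\Phi_\eps\xi$, the Feynman--Kac formula and Gaussian integration give
\begin{equation}\label{rep}
\bE\sum_kw_k\e^{\tau\lambda_k/2}=\bE\,\E\,\e^{\frac12\int_0^\tau p(X_s)\d s}
=\E\exp\Big\{\frac{h^2}8\int_0^\tau\!\!\int_0^\tau V_\eps^{\rm per}(W_s-W_u)\,\d s\,\d u\Big\},
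\end{equation}
where $V^{\rm per}_\eps$ is the periodization of $V_\eps$. Normalizing the weight in the middle term defines the \emph{joint measure} of $(\xi,X)$. Under it, $\xi$ has density proportional to $\sum_kw_k\e^{\tau\lambda_k/2}$. Given $\xi$, the path has the law $\mathbb Q_{p,\tau}$ with density proportional to $\exp\{\frac12\int_0^\tau p(X_s)\d s\}$.

The paths with $\sup_{s\le\tau}|W_s|>\ell/4$ contribute at most $C\exp\{Ch^2\tau^2\eps^{-d}-c\ell^2/\tau\}$ to \eqref{rep}. This will be $O(\e^{-\ell})$ whenever we pass from $\R^d$ to the torus. The other paths do not feel the periodization. So, up to this error, $W$ has the mean-field law under the joint measure.

\begin{lemma}\label{lem-loc}
Let $U$ be continuous on $\R^d$ and vanish at infinity. Assume that the spectrum of $\Delta+U$ has maximum $\lambda>0$, with normalized eigenfunction $\psi>0$. Consider a sequence of tori and smooth potentials with $\ell\to\infty$ and $\|p-U\|_*\to0$.
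\begin{enumerate}
\item[(a)] We have $\lambda_1\to\lambda$, $\limsup\lambda_2<\lambda$, and $\psi_1\to\psi$ in $H^1$ and in $L^1$.
\item[(b)] Let $\log\ell=o(\tau)$. Under $\mathbb Q_{p,\tau}$, the laws of $X_s$, $s\le\tau$, form a tight family. The occupation measure converges in probability to $\psi^2$. The path converges to $X^\psi$ in total variation on bounded time intervals. Jointly, $X_\tau$ converges in law to an independent point with density $\psi/\int\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The eigenvalue $\lambda$ is simple and isolated. So there is $\lambda'\in(0,\lambda)$ with
$$\la U,f^2\ra-\|\nabla f\|_2^2\le\lambda'\|f\|_2^2+(\lambda-\lambda')\la f,\psi\ra^2,\qquad f\in H^1(\R^d).$$
Apply the IMS localization formula to the regions $\{|x|<\ell/3\}$ and $\{|x|>\ell/4\}$. It shows that the same bound holds on $\T_\ell$, with $p$ in place of $U$, up to an error $o(1)\|f\|_{H^1}^2$. Normalized eigenfunctions with nonnegative eigenvalues are bounded in $H^1$. Hence the min-max principle gives $\lambda_1\to\lambda$, $\limsup\lambda_2\le\lambda'$ and $\psi_1\to\psi$ in $L^2$. Since $\|\nabla\psi_1\|_2^2=\la p,\psi_1^2\ra-\lambda_1\to\|\nabla\psi\|_2^2$, the convergence holds in $H^1$.

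For $f=\e^{\sqrt{\lambda/2}\,|x|}\psi_1$, the eigenvalue equation gives
$$\|\nabla f\|_2^2+(\lambda_1-\lambda/2)\|f\|_2^2=\la p,f^2\ra\le\la U,f^2\ra+o(1)\|f\|_{H^1}^2 .$$
As $U\le\lambda/4$ outside a fixed ball, $\|f\|_2$ is bounded. This yields convergence in $L^1$.

(b) Let $\mathbb S$ be the law of the stationary diffusion with drift $\nabla\psi_1/\psi_1$. It has invariant density $\psi_1^2$, and by (a) its spectral gap is bounded below. Put $u=1/\psi_1$. By the ground state transform, $\mathbb Q_{p,\tau}$ has density proportional to $u(X_0)u(X_\tau)$ with respect to $\mathbb S$. Since $\int u^2\psi_1^2=\ell^d$, the normalizing constant is $(\int\psi_1)^2+O(\ell^d\e^{-c\tau})$.

If $u$ is replaced by $u\wedge K$, the constant becomes $(\int\psi\wedge K\psi^2)^2+o(1)$. For large $K$, this replacement therefore makes an arbitrarily small error in total variation, and the new density is bounded. Tightness, the convergence of the occupation measure and the claim on $X_\tau$ now follow from stationarity and the spectral gap.

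The gap also shows that, on a bounded interval $[0,s]$, the path is close in total variation to the $\psi_1$-diffusion with initial density $\psi_1/\int\psi_1$. The drift $\nabla\psi/\psi$ is bounded, by Harnack's inequality and gradient estimates. Start the diffusions with the two drifts from $\psi_1^2$. By Girsanov's formula their relative entropy on $[0,s]$ is $\frac s2\|\nabla\psi_1-\psi_1\nabla\psi/\psi\|_2^2$, which tends to zero by (a). Pinsker's inequality and the truncation of $u$ finish the proof.
\end{proof}

\section{The Lifshitz tail: Proof of Theorem \ref{thm-tail}}

Put $S(p)=\sup\{\la p,f^2\ra\colon\|f\|_{H^1}=1\}$. Then $\lambda_1(p)>1$ if and only if $S(p)>1$. Write $G=(1-\Delta)^{-1}$ on $\T_\ell$, and use the same letter for its kernel.

\step1{The optimal potential and its Hessian}
Let $n$ be the largest number such that $n\|f\|_4^4\le\|f\|_{H^1}^4$ on $\T_\ell$. By compactness there is a positive optimizer $Q_\ell$. We normalize it by $(1-\Delta)Q_\ell=Q_\ell^3$, so that $\|Q_\ell\|_{H^1}^2=\|Q_\ell\|_4^4=n$. Cutting and (Q1) show that, after a shift,
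\begin{equation}\label{Ql}
n=2M+O(\ell^{-1/2}),\qquad Q_\ell\to Q\ \text{ in }H^1,\qquad\|Q_\ell\|_2^2=M+O(\ell^{-1/4}).
\end{equation}
For the last claim, note that $\|Q_\ell\|_2^2$ and $\|\nabla Q_\ell\|_2^2$ have sum $n$, while by \eqref{GN} their product is at least $M^2-C\ell^{-1/2}$. By elliptic regularity, all Sobolev norms of $Q_\ell$ are bounded uniformly in $\ell$.

Put $U=Q_\ell^2$ and $U_y=U(\cdot-y)$. The functions $\partial_iU$ converge in $L^2$ to $\partial_i(Q^2)$, and $\|U_y-U\|_2\ge c\,(|y|\wedge1)$. For any potential $q$, the map $y\mapsto\la q,U_y\ra$ and each of its derivatives are $O(\|q\|_*)$.

Let $P$ be the orthogonal projection of $L^2(\T_\ell)$ onto the span of $\partial_1U,\partial_2U$. Let $\Pi$ be the projection onto $\{U,\partial_1U,\partial_2U\}^\perp$. Define
$$T=Q_\ell\,G\,Q_\ell,\qquad B=T(1-T)^{-1}\Pi .$$

\begin{lemma}\label{lem-hess}
For small $h$, the following hold.
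\begin{enumerate}
\item[(i)] $0\le B\le\frac12-c$, and $\la q,Bq\ra+\|Pq\|_2^2\le C\|q\|_*^2$.
\item[(ii)] If $\|q\|_*\le c$, then
$$n\big(S(U+q)-1\big)=\la q,U\ra+\tfrac12\|Pq\|_2^2+\la q,Bq\ra+O(\|q\|_*^3).$$
\item[(iii)] $\tr\Phi B\Phi\le C\log(1/h)$. If also $\eps\to0$, then $\bE\,\e^{\la\Phi\xi,B\Phi\xi\ra}\sim c_0\,\eps^{-M/2\pi}$ for some $c_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The equation for $Q_\ell$ and its derivatives give $TU=U$ and $T\partial_iU=\frac13\partial_iU$. By Young's inequality, the Hilbert--Schmidt norm of $fGg$ is at most $C\|f\|_4\|g\|_4$. Approximating $Q$ by compactly supported functions, we see that $T$ converges in this norm to $T_\infty=Q(1-\Delta)^{-1}Q$ on $L^2(\R^2)$. By (Q2) and the Birman--Schwinger principle, $T_\infty$ has exactly three eigenvalues in $[\frac13,\infty)$. Hence $0\le T\Pi\le\frac13-c$, which is the first claim.

Define $J\colon L^2\to H^1$ by $Jq=G(Q_\ell q)$. Then $J^*f=Q_\ell f$ and $J^*J=T$. So $\la q,Tq\ra=\|Jq\|_{H^1}^2\le n\|q\|_*^2$. Since $B+P\le3T$, the second claim follows.

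(ii) The number $S(p)$ is the top of the spectrum of the self-adjoint operator $K_pf=G(pf)$ on $H^1$, whose norm is $\|p\|_*$. We have $K_U=JJ^*$. This operator has the simple eigenvalue $1$ with eigenvector $Q_\ell$, and the rest of its spectrum lies in $[0,\frac13]$. Also $K_qQ_\ell=Jq$. Second order perturbation theory gives
$$n\big(S(U+q)-1\big)=\la q,U\ra+\la Jq,(1-JJ^*)^{-1}Jq\ra_{H^1}+O(\|q\|_*^3),$$
where the inverse is the reduced resolvent. The middle term is the quadratic form of $T(1-T)^{-1}(P+\Pi)=\frac12P+B$.

(iii) Near the origin, $G(x)=\frac1{2\pi}\log\frac1{|x|}+\text{const}+o(1)$ as $x\to0$ and $\ell\to\infty$. We have
$$\tr\Phi T\Phi=\int V_\eps(x)\,G(x)\,\la Q_\ell,Q_\ell(\cdot-x)\ra\,\d x .$$
This is $O(\log(1/h))$. By \eqref{Ql}, it equals $\frac M{2\pi}\log\frac1\eps+\text{const}+o(1)$ as $\eps\to0$. The operator $B-T=T^2(1-T)^{-1}\Pi-T(1-\Pi)$ converges in trace norm, and $\Phi\to1$ strongly. So $\tr\Phi B\Phi$ has the same expansion with another constant. Moreover, $\Phi B\Phi$ converges in Hilbert--Schmidt norm to an operator with spectrum in $[0,\frac12)$. Finally,
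$$\bE\,\e^{\la\Phi\xi,B\Phi\xi\ra}=\e^{\tr\Phi B\Phi}\,{\det}_2(1-2\Phi B\Phi)^{-1/2},$$
and the regularized determinant $\det_2$ is continuous in Hilbert--Schmidt norm.
\end{proof}

\step2{The tube property}
Let $N=\|\Phi\xi\|_*$. Writing $\Phi\xi=(1-\Delta)G\Phi\xi$ and integrating by parts gives $N\le\|G\Phi\xi\|_\infty+\|\nabla G\Phi\xi\|_\infty$. These two Gaussian fields have variance $O(\log(1/h))$, and their increments have standard deviation at most $C|x-y|/\eps$. Dudley's bound gives the first estimate in
\begin{equation}\label{N}
\bE N\le C\log(1/h),\qquad\bP(N>\bE N+r)\le\e^{-cr^2}.
\end{equation}
The second is Gaussian concentration, since $\|\Phi g\|_*\le C\|g\|_2$.

By (G), outside an event of probability $\e^{-(M+c')/h^2}$ there is $g$ with
$$\|g\|_2^2\le2M+2c',\qquad\|p-\Phi g\|_*\le2h\,\bE N=o(1).$$
If $S(p)>1$, then $S(\Phi g)\ge1-o(1)$. We claim that, given $\delta>0$, this forces $\eps<\delta$ and $\inf_x\|\Phi g-U_x\|_2<\delta$, provided $c'$ and $h$ are small.

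To see this, take any sequence with $c',h\to0$. Pick $f\ge0$ with $\|f\|_{H^1}^2=2M$ and
$$2M-o(1)\le\la g,\Phi f^2\ra\le\|g\|_2\|\Phi f^2\|_2\le\|g\|_2\|f\|_4^2\le2M+o(1).$$
By cutting and (Q1), $f\to Q$ after shifts. Then $\|\Phi_\eps Q^2\|_2\to\|Q^2\|_2$. This forces $\eps\to0$, because $|\widehat\varphi|<1$ away from the origin. Near-equality in the Cauchy--Schwarz inequality gives $g\to Q^2$, and hence $\Phi g\to Q^2$, in $L^2$. This proves the claim.

Part (c) follows, and so does part (b) for $\eps\ge\eps_0$, for any fixed $\eps_0>0$. From now on we assume $\eps\le\eps_0$.

\step3{Removing the shifts}
We use a device of Siegmund and Yakir \cite{SY}. Put $a=n/\|\Phi U\|_2^2\ge1$ and
$$I(p)=\int_{\T_\ell}\exp\big\{ah^{-2}\la p,U_y-U\ra\big\}\,\d y .$$
Then $\int_{\T_\ell}I(p(\cdot+x))^{-1}\d x=1$. By stationarity, $\bP(\mathcal F)=\ell^2\,\bE[1/I(p);\mathcal F]$ for every shift-invariant event $\mathcal F$.

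Write $D(p)=\inf_x\|p-U_x\|_*$. Fix a small $\delta>0$ and take $\mathcal F=\{S(p)>1,\,D(p)\le\delta\}$. Integrating over $|y|\le h^2$ shows that $I\ge ch^4$ on $\mathcal F$. We now discard the part of $\mathcal F$ on which $\|p-U\|_*>\delta$. Let $\delta'$ be a small multiple of $\delta^2$. Where $D(p)>\delta'$, part (c) applies. Otherwise $\|p-U_x\|_*\le\delta'$ for some $x$, and then $\|U_x-U\|_2\ge c\delta$. For $|y-x|\le\delta'$ we get
$$\la p,U_y-U\ra\ge\tfrac12\|U_x-U\|_2^2-C\delta'\ge c\delta^2 .$$
So $I\ge\e^{c/h^2}$ there, and this part contributes $o(\bP(\mathcal F))$. Altogether, with $c=c(\delta)>0$,
\begin{equation}\label{red}
\begin{gathered}
\bP(S(p)>1)=(1+o(1))\,\ell^2\mathcal J+O\big(\e^{-(M+c)/h^2}\big),\\
\mathcal J=\bE\big[1/I(p);\ S(p)>1,\ \|p-U\|_*\le\delta\big].
\end{gathered}
\end{equation}

Next we shift $\xi$ by $a\Phi U/h$. This turns $p$ into $U+q$, where
$$q=h\Phi\xi+r,\qquad r=a\Phi^2U-U,\qquad\la r,U\ra=0,\qquad\|r\|_2\le C\eps^2 .$$
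The Cameron--Martin formula gives
\begin{equation}\label{CM}
\mathcal J=\e^{-an/2h^2}\,\bE\,\Xi,\qquad
\Xi=\frac{\e^{-ah^{-2}\la q,U\ra}}{I(U+q)}\,\mathbf 1\{S(U+q)>1,\ \|q\|_*\le\delta\}.
\end{equation}
We have $n-\|\Phi U\|_2^2=\frac12\int V_\eps(y)\|U_y-U\|_2^2\,\d y$. Since $V$ is radial and $\ell^{-1/2}=o(h^2)$, Taylor expansion yields
\begin{equation}\label{an}
an/2=M+(b+o(1))\eps^2+O(\eps^4)+o(h^2).
\end{equation}

Define $y_*$ by $y_*\cdot\nabla U=-Pq$, so that $|y_*|\le C\|q\|_*$. Using $\la U,U_y-U\ra=-\frac12\|U_y-U\|_2^2$ and completing the square, we find
\begin{equation}\label{taylor}
\la U+q,U_y-U\ra=\tfrac12\|Pq\|_2^2-\tfrac12\|(y-y_*)\cdot\nabla U\|_2^2+O\big(|y|^3+|y|^2\|q\|_*\big).
\end{equation}

\step4{A moment bound, and the proof of (b)}
Restrict the integral $I(U+q)$ to $|y-y_*|\le h$ and use \eqref{taylor}. Bound $-\la q,U\ra$ from above by Lemma \ref{lem-hess}(ii). The two terms $\frac12\|Pq\|_2^2$ cancel, and we obtain
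$$\Xi\le Ch^{-2}\exp\big\{ah^{-2}\big(\la q,Bq\ra+C\delta\|q\|_*^2\big)\big\},$$
with $C$ independent of $\delta$. Fix $\kappa>1$ with $\kappa^4B\le\frac12-c$, and take $\eps_0$ so small that $a\le\kappa$. Then
$$\Xi\le Ch^{-2}\,\e^{C\eps^4/h^2}\exp\big\{\kappa^2\la\Phi\xi,B\Phi\xi\ra+C\delta N^2\big\}.$$
We have $\bE\exp\{\kappa^4\la\Phi\xi,B\Phi\xi\ra\}\le\exp\{C\tr\Phi B\Phi\}\le h^{-C}$. Now fix $\delta$ small enough. H\"older's inequality and \eqref{N} give
\begin{equation}\label{mom}
(\bE\,\Xi^\kappa)^{1/\kappa}\le\exp\big\{C\eps^4/h^2+C\log^2(1/h)\big\}.
\end{equation}
If $\eps\ge h^{2/3}$, then $\log^2(1/h)=o(\eps^2/h^2)$. For small $\eps_0$, part (b) therefore follows from \eqref{red}--\eqref{an} and \eqref{mom}.

\step5{Proof of (a)}
Let $\eps\le h^{2/3}$. Write $\xi=\eta\,\Phi U/\|\Phi U\|_2+\xi'$, where $\eta$ is standard normal and independent of $\xi'$. Then $\la q,U\ra=h\|\Phi U\|_2\,\eta$. Put $\zeta=\Phi\xi'$ and
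$$\mathcal C=\{|\eta|\le h^{-1/4},\ \|\zeta\|_*\le h^{-1/4}\}.$$
By \eqref{N}, \eqref{mom} and H\"older's inequality, $\bE[\Xi;\mathcal C^{\rm c}]\le\exp\{-ch^{-1/2}\}$.

The following estimates are uniform on $\mathcal C$. We have $\|q\|_*\le Ch^{3/4}$, so $h^{-2}\|q\|_*^3=o(1)$. The difference $q/h-\zeta$ is a multiple of $U$ plus a function of $L^2$-norm $O(h^{1/3})$. Since $BU=PU=0$, Lemma \ref{lem-hess}(i) gives
$$h^{-2}\la q,Bq\ra=\la\zeta,B\zeta\ra+o(1),\qquad h^{-2}\|Pq\|_2^2=\|P\zeta\|_2^2+o(1).$$
Both quantities are $O(h^{-1/2})$, and $a=1+O(h^{4/3})$.

For $|y|\ge h^{7/10}$ we have
$$\la U+q,U_y-U\ra\le-c(|y|\wedge1)^2+Ch^{3/4}(|y|\wedge1)\le-ch^{7/5},$$
so these $y$ are negligible in $I(U+q)$. For the other $y$, the error in \eqref{taylor} is $o(h^2)$. Therefore
$$I(U+q)\sim\frac{2\pi h^2}{\|\partial_1(Q^2)\|_2^2}\,\e^{\frac12\|P\zeta\|_2^2}.$$

Put $\sigma=\la\zeta,B\zeta\ra+\frac12\|P\zeta\|_2^2$. By Lemma \ref{lem-hess}(ii), the event $\{S(U+q)>1\}$ lies between two events of the form $\{\|\Phi U\|_2\,\eta/h>-\sigma\pm o(1)\}$. The threshold for $\eta$ is $O(h^{1/2})$, where the normal density is asymptotic to $(2\pi)^{-1/2}$. Integrating $\e^{-a\|\Phi U\|_2\eta/h}$ over $\eta$ thus gives $(1+o(1))\,h\,(4\pi M)^{-1/2}\e^{\sigma}$. Hence, for a constant $c_1>0$,
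$$\bE[\Xi;\mathcal C]\sim c_1h^{-1}\,\bE\big[\e^{\la\zeta,B\zeta\ra};\ \|\zeta\|_*\le h^{-1/4}\big].$$
The restriction can be dropped, by H\"older's inequality as before. Since $\|B\Phi^2U\|_2=O(\eps^2)$, replacing $\xi'$ by $\xi$ changes the quadratic form by $O(\eps^2)$ in trace norm. Lemma \ref{lem-hess}(iii) now gives $\bE\,\Xi\sim c_0c_1h^{-1}\eps^{-M/2\pi}$. Together with \eqref{red}--\eqref{an}, this proves (a). \qed

\section{The critical point: Proofs of Theorems \ref{thm-crit} and \ref{thm-gamma}}

In this section $d=2$. By Brownian scaling, $\alpha_\eps(\tau)$ has the law of $\tau\alpha_{\eps/\sqrt\tau}(1)$. Since $\E V(W_s)=\frac1{2\pi s}+O(s^{-2})$,
\begin{equation}\label{aeps}
a_\eps:=\E\alpha_\eps(1)=\tfrac1\pi\log\tfrac1\eps+\text{const}+o(1),\qquad\eps\to0 .
\end{equation}
For real $n\ge2$, put
$$m_\eps(\beta)=\E\e^{\beta\gamma_\eps},\qquad\beta_n=\beta_c(1-1/n),\qquad\overline m(n)=\sup_{\eps\ge0}m_\eps(\beta_n).$$
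As $\gamma_\eps$ is centered, $m_\eps$ is nondecreasing on $[0,\infty)$. Hence $\overline m$ is nondecreasing.

\step1{Changing the cutoff}
The following lemma uses a Tanaka-type formula, as in \cite{BK}.

\begin{lemma}\label{lem-cut}
For $0\le\eps'\le\eps$ and $\eps$ small, $\P(|\gamma_\eps-\gamma_{\eps'}|>\eps^{1/4})\le\exp\{-c\eps^{-1/6}\}$.
\end{lemma}

\begin{proof}
The gradient of the heat kernel, integrated over the time interval $[0,\tau]$, is $\Gamma_\tau(x)=-\frac{x}{\pi|x|^2}\e^{-|x|^2/2\tau}$. It\^o's formula and the stochastic Fubini theorem give
$$\gamma_\eps=\int_0^1\Big(\int_0^s(V_\eps*\Gamma_{1-s})(W_s-W_u)\,\d u\Big)\cdot\d W_s .$$
Uniformly in $\tau$, we have $|\Gamma_\tau|\le C/|x|$ and $|\nabla\Gamma_\tau|\le C/|x|^2$. Hence $|V_\eps*\Gamma_\tau-\Gamma_\tau|\le C\eps^{1/2}|x|^{-3/2}$. By time reversal and Kac's moment formula, $\int_0^s|W_s-W_u|^{-3/2}\d u$ has $L^k$-norm at most $Ck$. The Burkholder--Davis--Gundy inequality, whose constant is $O(\sqrt k)$, gives $\|\gamma_\eps-\gamma_{\eps'}\|_{L^k}\le Ck^{3/2}\eps^{1/2}$ for $k\ge2$. Apply Markov's inequality with $k=c\eps^{-1/6}$.
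\end{proof}

\step2{Decomposition by droplet size}

\begin{lemma}\label{lem-dec}
Fix $A\ge1$. Let $\Lambda$ be large, $\Lambda^{-A}\le\eps\le1$ and $\beta_c/2\le\beta\le\beta_c(1+1/\Lambda)$. Take $\ell=\Lambda^{5A}$ and $p=2\sqrt\beta\,\Phi_\eps\xi$, and put
$$F(\lambda)=\tfrac12\e^{\lambda/2}\,\bE\sum_kw_k\mathbf 1\{\lambda_k>\lambda\}.$$
\begin{enumerate}
\item[(a)] $\E\e^{\beta\alpha_\eps(1)}=\int_\R F(\lambda)\,\d\lambda+O(\e^{-\ell})$.
\item[(b)] For all $\lambda\ge\Lambda$,
$$F(\lambda)\le C\eps^{-\beta_c/\pi}\lambda^{\theta-1}\exp\big\{(1-\beta_c/\beta)\lambda/2-c\eps^2\lambda^2\big\}.$$
If $\Lambda\to\infty$, $\beta\to\beta_c$ and $\eps\lambda$ stays bounded, then, with $c_2=c_2(\varphi)>0$,
$$F(\lambda)\sim c_2\,\eps^{-\beta_c/\pi}\lambda^{\theta-1}\exp\big\{(1-\beta_c/\beta)\lambda/2-b\eps^2\lambda^2/2M\big\}.$$
\item[(c)] $\int_{-\infty}^\Lambda F(\lambda)\,\d\lambda\le C\e^{\beta a_\eps}\min\{\e^\Lambda,\overline m(\Lambda)\}$.
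\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is \eqref{rep} with $\tau=1$.

(b) Dilate space by $\sqrt\lambda$. The level $\lambda$ becomes $1$, and the weights $w_k$ do not change. The noise strength, the cutoff and the side of the torus become
\begin{equ*}\end{equ*}
\begin{equation}\label{scale}
h=2\sqrt{\beta/\lambda},\qquad\widetilde\eps=\eps\sqrt\lambda,\qquad\widetilde\ell=\ell\sqrt\lambda .
\end{equation}
Thus $M/h^2=\beta_c\lambda/2\beta$ and $\widetilde\eps^{\,2}/h^2=\eps^2\lambda^2/4\beta$. For any fixed $K$ and $\Lambda\le\lambda\le K\eps^{-2}$, Theorem \ref{thm-tail} applies, with a larger value of $A$.

Suppose first that $\widetilde\eps\le h^{2/3}$. By Theorem \ref{thm-tail}(c) and $\sum_kw_k=1$, we may restrict to dilated potentials that are arbitrarily close to a shift of $Q^2$. For these, Lemma \ref{lem-loc}(a) shows that only the first eigenvalue can exceed $1$, and that $\widetilde\ell^{\,2}w_1$ is arbitrarily close to $(\int Q)^2/M$. Both claims then follow from Theorem \ref{thm-tail}(a). This case includes bounded $\eps\lambda$.

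If $\widetilde\eps\ge h^{2/3}$, use Theorem \ref{thm-tail}(b). Here $\eps^2\lambda^2\ge c\lambda^{1/3}$, which absorbs the power of $\lambda$.

Finally, let $\lambda>K\eps^{-2}$. By \eqref{rep} and Markov's inequality,
$$\bE\sum_kw_k\mathbf 1\{\lambda_k>\lambda\}\le\inf_{\tau>0}\e^{-\tau\lambda/2+C\tau^2/\eps^2}=\e^{-c\eps^2\lambda^2}.$$
This suffices if $K$ is large.

(c) The integral equals $\bE\sum_kw_k\e^{(\lambda_k\wedge\Lambda)/2}$, which is at most $\e^{\Lambda/2}$. With $\tau=1-2/\Lambda$ we have $\lambda_k\wedge\Lambda\le\tau\lambda_k+2$. By \eqref{rep} and scaling, the integral is therefore at most
$$C\,\E\e^{\beta\alpha_\eps(\tau)}=C\e^{\beta\E\alpha_\eps(\tau)}\,m_{\eps/\sqrt\tau}(\beta\tau).$$
It remains to note that $\E\alpha_\eps(\tau)\le a_\eps$ and $\beta\tau\le\beta_\Lambda$.
\end{proof}

\step3{Induction on scales}

\begin{lemma}\label{lem-ind}
We have $\overline m(n)\le Cn^3$ for all $n\ge2$.
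\end{lemma}

\begin{proof}
Let $x$ be large and $x^{-18}\le\eps\le1$. Apply Lemma \ref{lem-dec} with $\beta=\beta_x$ and $\Lambda=x^{1/6}$. By \eqref{aeps}, the factor $\e^{-\beta a_\eps}\eps^{-\beta_c/\pi}$ is bounded. Since $\int_0^\infty\lambda^{\theta-1}\e^{-\lambda/2x}\d\lambda=Cx^\theta$, we get
$$m_\eps(\beta_x)\le C\omega(x),\qquad\omega(x)=x^\theta+\min\big\{\e^{x^{1/6}},\overline m(x^{1/6})\big\}.$$
This also holds for $\eps\ge1$, where $\gamma_\eps$ is bounded. By Lemma \ref{lem-cut} and Markov's inequality, for \emph{every} $\eps\ge0$,
$$\P(\gamma_\eps>x)\le\P(\gamma_{\eps\vee x^{-18}}>x-1)+\e^{-cx^3}\le C\omega(x)\,\e^{-\beta_cx}.$$
Hence $\overline m(n)\le C+C\int_{x_0}^\infty\omega(x)\e^{-\beta_cx/n}\d x$ for a fixed $x_0$. The first term of the minimum shows that $\overline m(n)$ is finite, and that the range $x>n^3$ contributes $O(1)$. For $x\le n^3$ we use the second term. This gives
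$$\overline m(n)\le Cn^{1+\theta}+Cn\,\overline m(\sqrt n),\qquad n\ge4 .$$
Since $1+\theta<\frac52$, the claim follows by induction over the intervals $[n_0^{2^j},n_0^{2^{j+1}}]$, with $n_0$ large.
\end{proof}

\step4{Proof of Theorem \ref{thm-gamma}}
Apply Lemma \ref{lem-dec} with $\beta=\beta_n$, $\eps=n^{-18}$ and $\Lambda=n^{1/10}$. By Lemma \ref{lem-ind}, the levels below $\Lambda$ contribute $O(n^{3/10})=o(n^\theta)$ to $m_\eps(\beta_n)$. For the others, substitute $\lambda=ny$ and use \eqref{aeps} and dominated convergence. For some $c_3>0$,
$$m_\eps(\beta_n)\sim c_3\,n^\theta\int_0^\infty y^{\theta-1}\e^{-y/2}\,\d y .$$
The event $\{|\gamma-\gamma_\eps|>\eps^{1/4}\}$ has probability at most $\e^{-cn^3}$. By H\"older's inequality with exponent $\beta_{2n}/\beta_n$, it contributes at most $\overline m(2n)\e^{-cn^2}$ to $m_0(\beta_n)$ and to $m_\eps(\beta_n)$. Hence $m_0(\beta_n)\sim m_\eps(\beta_n)$. \qed

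\step5{Proof of Theorem \ref{thm-crit}}
Rescale the path to the time interval $[0,1]$. Its weight becomes $\e^{\beta\alpha_\eps(1)}$ with $\eps=t^{-1/2}$. Apply Lemma \ref{lem-dec} with $\Lambda=t^{1/20}$. Here $\e^{\beta a_\eps}\asymp\eps^{-\beta_c/\pi}=t^{M/4\pi}$. By Lemma \ref{lem-ind}, the levels below $\Lambda$ contribute $O(t^{M/4\pi+3/20})$ to $Z_{\beta,t}$, and $\frac3{20}<\frac\theta2$. By Lemma \ref{lem-dec}(b) and dominated convergence,
\begin{equation}\label{L1}
t^{-\frac M{4\pi}-\frac\theta2}\,\sqrt t\,F(y\sqrt t)\longrightarrow c_2\,\pi_z(y)\mathbf 1\{y>0\}\qquad\text{in }L^1(\R,\d y).
\end{equation}
Since $\frac M{4\pi}+\frac\theta2=\frac34+\frac M{8\pi}$, this proves \eqref{Zcrit}.

We now add a variable $\widehat\lambda$ to the joint measure. Let $(\widehat\lambda,\xi)$ have the law proportional to
$$\tfrac12\e^{\lambda/2}\sum_kw_k\mathbf 1\{\lambda_k>\lambda\}\,\d\lambda\,\bP(\d\xi).$$
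Given $(\widehat\lambda,\xi)$, let the path have the law $\mathbb Q_{p,1}$. Integrating out $\lambda$ gives back the joint measure. By \eqref{L1}, $\widehat\lambda/\sqrt t$ converges to $Y$ in total variation.

Condition on $\widehat\lambda=\lambda=y\sqrt t$, with $y>0$ fixed, and dilate as in \eqref{scale}. The conditional law of $\xi$ has density at most $\e^{(M+o(1))/h^2}$, and it is carried by $\{\lambda_1>\lambda\}$. By Theorem \ref{thm-tail}(c), the dilated potential, suitably shifted, converges in probability to $Q^2$ in the norm $\|\cdot\|_*$. The time horizon is now $\lambda$, and $\log\widetilde\ell=o(\lambda)$.

So Lemma \ref{lem-loc}(b) applies with $\psi=Q/\sqrt M$. It shows that $(\sqrt\lambda\,W_{s/\lambda})_{s\le\lambda}$ converges to the Pekar process of $Q$, together with its endpoint and its occupation measure. In the present units, the process in the theorem is $t^{1/4}W_{s/\sqrt t}=y^{-1/2}\sqrt\lambda\,W_{ys/\lambda}$. Integration over $y$ completes the proof. \qed

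\section{The phase diagram: Proof of Theorem \ref{thm-phase}}

Part (c) is contained in Theorem \ref{thm-crit}. For $d=2$ and $\beta<\beta_c$, Lemmas \ref{lem-cut} and \ref{lem-ind} show that $\e^{\beta\gamma_\eps}\to\e^{\beta\gamma}$ in $L^1$, which is (a). It remains to prove (b), and (a) for $d\ge3$. Except in Step 4, $\beta$ is as in (b), and $\rho=\rho(\beta)$.

\step1{Maximizers}

\begin{lemma}\label{lem-cc}
Let $f_j\ge0$ be functions on $\R^d$, or on tori with $\ell\to\infty$. Assume that $\|f_j\|_2=1$, $\cE(f_j)\ge\rho-o(1)$ and $H(f_j^2)\ge c$. Then, along a subsequence and after shifts, $f_j$ converges in $L^2$ to a maximizer of \eqref{rho}.
\end{lemma}

\begin{proof}
Since $H$ is bounded, $(f_j)$ is bounded in $H^1$. By cutting, we may work on $\R^d$. As $H(f^2)\le C\sup_x\int_{|y-x|\le1}f^2$, we may assume that $f_j$ has a weak limit $\psi$ with $m=\|\psi\|_2^2>0$. Local compactness gives $\cE(f_j)=\cE(\psi)+\cE(f_j-\psi)+o(1)$. If $\|f\|_2^2=m'\in(0,1]$, then $\cE(f/\sqrt{m'})\le\rho$ means
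$$\cE(f)\le m'\rho-(1/m'-1)\beta H(f^2).$$
Applied to both terms, this yields $\rho\le\rho-(1/m-1)\beta H(\psi^2)$. Hence $m=1$.
\end{proof}

For $\beta>\beta_c$, the lemma applies to every nonnegative maximizing sequence. For $d\ge3$, the Young and Sobolev inequalities give $H(f^2)\le C\min\{1,\|\nabla f\|_2^3\}$ when $\|f\|_2=1$. So $H$ is bounded below along minimizing sequences for \eqref{betac}, and the lemma applies to them at $\beta=\beta_c$. In both cases a maximizer $\psi\ge0$ exists. It solves
\begin{equation}\label{EL}
(\Delta+U)\psi=\lambda\psi,\qquad U=2\beta V*\psi^2,\qquad\lambda=2\rho+2\beta H(\psi^2)>0 .
\end{equation}
Thus $\psi$ is the positive ground state of $\Delta+U$.

\step2{A lower bound}
We show that
\begin{equation}\label{Zinf}
\e^{-\rho t}Z_{\beta,t}\to\infty .
\end{equation}
Since $H$ is convex, $\beta tH(L_t)\ge\frac12\int_0^tU(x+W_s)\,\d s-\beta tH(\psi^2)$ for every $x$. Take distinct points $x_1,\dots,x_k$ in the unit ball, and disjoint weak neighborhoods $O_i$ of the measures $\psi^2(\cdot+x_i)$. On $\{L_t\in O_i\}$, use the inequality with $x=x_i$. The ground state transform for \eqref{EL} and the ergodic theorem give
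$$\liminf_{t\to\infty}\e^{-\rho t}\,\E\big[\e^{\beta tH(L_t)};L_t\in O_i\big]\ge\psi(x_i)/\|\psi\|_\infty\ge c .$$
Since $k$ is arbitrary, \eqref{Zinf} follows.

\step3{The potential under the joint measure}
Use \eqref{rep} with $\tau=t$, $\ell=t^2$, $\eps=1$ and $h^2=4\beta/t$. Let $g$ be the function of least $L^2$-norm with $\|p-\Phi g\|_\infty\le t^{-1/4}$. We have $\bE\|p\|_\infty\le C\sqrt{(\log t)/t}$. For large $t$, (G) therefore gives
\begin{equation}\label{gtail}
\bP(\|g\|_2>r)\le\e^{-tr^2/8\beta},\qquad r\ge0 .
\end{equation}
Let $f$ be the normalized ground state of $\Delta+\Phi g$. Completing the square gives
\begin{equation}\label{square}
\mathcal G(g):=\frac{\lambda_1(\Phi g)}2-\frac{\|g\|_2^2}{8\beta}=\cE(f)-\frac{\|g-2\beta\Phi f^2\|_2^2}{8\beta}.
\end{equation}
By cutting, $\cE(f)\le\rho+o(1)$.

The weight of $\xi$ in \eqref{rep} is at most $\exp\{t\lambda_1(\Phi g)/2+t^{3/4}\}$, and $\lambda_1(\Phi g)\le C\|g\|_2$. By \eqref{gtail}, the event $\{\|g\|_2>r_0\}$ contributes at most $\e^{-t}$ if $r_0$ is large. Also by \eqref{gtail}, $\bE[\e^{t\|g\|_2^2/8\beta};\|g\|_2\le r_0]\le Ct$. Hence, for any $s$, the event $\{\mathcal G(g)\le s\}$ contributes at most $\e^{st+o(t)}+\e^{-t}$.

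This has two consequences. First, $Z_{\beta,t}\le\e^{\rho t+o(t)}$. Second, by \eqref{Zinf}, $\mathcal G(g)\to\rho$ in probability under the joint measure. In view of \eqref{square},
\begin{equation}\label{conc}
\cE(f)\to\rho\quad\text{and}\quad\|p-2\beta V*f^2\|_\infty\to0\qquad\text{in probability}.
\end{equation}

\step4{The diffusive phase for $d\ge3$}
Put $R_t=\|\int_0^t\varphi(\cdot-W_s)\d s\|_2$, so that $tH(L_t)=R_t^2/2t$. By the ergodic theorem, $R_t^2/t\to v:=2\E\int_0^\infty V(W_s)\d s$ in probability. For small $\kappa>0$, Jensen's inequality and Khasminskii's lemma give
$$\E\e^{\kappa R_t^2/t}\le\E\e^{2\kappa\int_0^\infty V(W_s)\d s}<\infty .$$
Given any $\beta'>0$, choose $K$ with $\sqrt{Kv}<K/2\beta'$. For $\tau=K/u^2$, uniform integrability gives $\E\e^{uR_\tau}\to\e^{\sqrt{Kv}}$ as $u\downarrow0$. The triangle inequality and the Markov property give $\E\e^{uR_t}\le(\E\e^{uR_\tau})^{t/\tau+1}$. So there is $u_0=u_0(\beta')>0$ such that
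\begin{equation}\label{subg}
\E\e^{uR_t}\le C\e^{tu^2/2\beta'},\qquad0\le u\le u_0,\quad t>0 .
\end{equation}

Now let $\beta<\beta'<\beta_c$. For every $u$ we have $\E\e^{uR_t}\le\e^{tu^2/2\beta_c}Z_{\beta_c,t}$, and $Z_{\beta_c,t}=\e^{o(t)}$ by Step 3. Thus \eqref{subg} extends to all $u\ge0$. Take $u=\eta\sqrt{\beta/t}$ and average over a standard normal $\eta$. This gives $\sup_tZ_{\beta,t}<\infty$ for every $\beta<\beta_c$. Hence $\e^{\beta tH(L_t)}\to\e^{\beta v/2}$ in $L^1$, which proves (a).

\step5{Proof of (b)}
There is $\delta_0>0$ with $\widehat\P_{\beta,t}(H(L_t)\le\delta_0)\to0$. If $\rho>0$, this follows from \eqref{Zinf}. If $\beta=\beta_c$ and $d\ge3$, use \eqref{subg} with $\beta'=2\beta_c$. It gives $\P(R_t>r)\le C\e^{-\beta_cr^2/t}$ for $r\le u_0t/2\beta_c$. So $\E[\e^{\beta_ctH(L_t)};H(L_t)\le\delta_0]$ is bounded for small $\delta_0$, and \eqref{Zinf} applies again.

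Under the joint measure and given the path, $p$ is the sum of $2\beta V*L_t(\cdot-X_0)$ and a field with the law of $h\Phi\xi$ under $\bP$. Since $\|V*L_t\|_\infty\ge2H(L_t)$, we get $\|p\|_\infty\ge\beta\delta_0$ with probability tending to one. By \eqref{conc} and $\|V*f^2\|_\infty^2\le CH(f^2)$, also $H(f^2)\ge c$ with probability tending to one.

By Lemma \ref{lem-cc} and \eqref{conc}, there are therefore sets $\mathcal A_t$ of potentials, with probability tending to one, that have the following property. Every sequence $p_j\in\mathcal A_{t_j}$ with $t_j\to\infty$ has a subsequence that, after shifts, converges uniformly to $2\beta V*\psi^2$ for some maximizer $\psi$. By \eqref{EL}, Lemma \ref{lem-loc}(b) applies along that subsequence. Both assertions of (b) follow. \qed

\section{White noise: Proof of Theorem \ref{thm-gumbel}}

For a torus or a square $D$, let $\mu(D)$ be the top eigenvalue of $\Delta+\Phi_{\eps'}\xi-\frac1{2\pi}\log\frac1{\eps'}$ on $D$. On squares we impose Dirichlet conditions. Let $x\to\infty$ and put $u(x)=c_*x^\theta\e^{-Mx}$. Note that $u(x+o(1))\sim u(x)$. All estimates below are uniform in $0<\eps'\le x^{-61}$.

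\step1{Tori of polynomial size}
We show that, uniformly in $x^3\le\ell\le x^5$,
\begin{equation}\label{white}
\bP(\mu(\T_\ell)>x)\sim\ell^2u(x).
\end{equation}
We compare $p'=\Phi_{\eps'}\xi$ with $p=\Phi_\eps\xi$, where $\eps=x^{-60}$, by the exponential transform of \cite{HaL}. Put
$$Y=G(p'-p),\qquad\kappa=\bE[2Yp+|\nabla Y|^2],\qquad Z=2Yp+|\nabla Y|^2-\kappa .$$
Then $\kappa=\int(V_{\eps'}-V_\eps)G-\bE Y^2=\frac1{2\pi}\log(\eps/\eps')+o(1)$. For $f=\e^Yv$, integration by parts gives
\begin{equation}\label{transf}
\la p'-\kappa,f^2\ra-\|\nabla f\|_2^2=\int\e^{2Y}\Big[\big((1-2Y)p+Y+Z\big)v^2-|\nabla v|^2\Big].
\end{equation}

The spectral density of $Y$ is at most $C(\eps^4\wedge|k|^{-4})$. Thus $Y$ has variance $O(\eps^2)$, and its increments over a distance $r$ have variance $O(\eps^{1/4}r^{7/4})$. The spectral density of $\nabla Y$ and the cross-spectral density of $(Y,p)$ are $O(\eps^2\wedge|k|^{-2})$. By the Hausdorff--Young inequality, the covariance functions of $Y$, of $p$, of $\nabla Y$ and of the pair $(Y,p)$ have $L^6$-norms
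$$O(\eps^{7/3}),\qquad O(\eps^{-5/3}),\qquad O(\eps^{1/3}),\qquad O(\eps^{1/3}),$$
respectively. By Wick's formula, the covariance functions of $Yp$ and of $|\nabla Y|^2$ have $L^3$-norm $O(\eps^{2/3})$. The kernel of $G^{1/2}$ is bounded in $L^{3/2}$, so $\bE\|Z\|_{H^{-1/2}}^2\le C\ell^2\eps^{2/3}$. By Gaussian concentration and hypercontractivity, outside an event of probability $\e^{-x^2}$,
$$\|Y\|_\infty\le\eps x^2,\qquad\|p\|_\infty\le x^2/\eps,\qquad\|Y\|_{C^{3/4}}\le1,\qquad\|Z\|_{H^{-1/2}}\le x^{-10}.$$

Functions in $C^{3/4}$ are multipliers of $H^{1/2}$, and $\|v^2\|_{H^{1/2}}\le C\|v^2\|_{W^{1,4/3}}\le C\|v\|_{H^1}^2$. Also $\e^{2Y}(1-2Y)=1+O(Y^2)$. With $\lambda=x+\frac1{2\pi}\log\frac1\eps$, identity \eqref{transf} therefore yields
$$\la p'-\kappa-\lambda,f^2\ra-\|\nabla f\|_2^2=\la p,v^2\ra-\big(1+O(x^{-10})\big)\big(\|\nabla v\|_2^2+\lambda\|v\|_2^2\big).$$
So the event $\{\lambda_1(p')>\kappa+\lambda\}$ lies between the events $\{\lambda_1((1\pm Cx^{-10})p)>\lambda\}$. After dilation by $\sqrt\lambda$, Theorem \ref{thm-tail}(a) shows that both have probability asymptotic to
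$$c_*\,\ell^2\lambda^{3/2}(\eps\sqrt\lambda)^{-M/2\pi}\e^{-M\lambda}\sim\ell^2u(x).$$
Since $\kappa+\lambda=x+\frac1{2\pi}\log\frac1{\eps'}+o(1)$, this proves \eqref{white}.

\step2{Large tori}
Let $q_s(x)=\bP(\mu(D)>x)$ for a square $D$ of side $s$. This number is the same in all tori of side at least $s+1$. Since $\mu(D)\le\mu(\T_{s+1})$, \eqref{white} gives $q_s(x)\le(1+o(1))s^2u(x)$ for $2x^3\le s\le3x^4$.

Let $\ell\ge x^4$ and $k=\lfloor\ell/x^4\rfloor$. Divide $\T_\ell$ by a grid into $k^2$ equal squares, and shrink each to side $s=\ell/k-1$. The eigenvalues of these large squares are independent. Add $O(k^2x)$ small squares of side $10x^3$, centered on the grid lines at spacing about $x^3$. The probability that one of the small squares has $\mu>x-1$ is $O(k^2x^7u(x))=o(\ell^2u(x))$.

There are functions $\chi_j$, each supported in one large or small square, with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le Cx^{-6}$. Domain monotonicity and the IMS formula give
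$$1-(1-q_s(x))^{k^2}\le\bP(\mu(\T_\ell)>x)\le1-\big(1-q_s(x-Cx^{-6})\big)^{k^2}+o(\ell^2u(x)).$$
The case $k=1$, combined with \eqref{white}, shows that $q_s(x)\sim s^2u(x)$ for these $s$.

Now let $\ell\to\infty$, and choose $x$ with $\ell^2u(x)=\e^{-y}$. Both bounds converge to $1-\exp\{-\e^{-y}\}$, and $Mx=2\log\ell+\theta\log\log\ell+c+y+o(1)$ for a constant $c$. The convergence is uniform in $\eps'$, so it carries over to $\Lambda_\ell$. \qed

\end{document}
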